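\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbf}{\mathbb F}
\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Euclidean distortion on Cartan-Hadamard manifolds]{Optimal Euclidean distortion for finite subsets of Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how well finite subsets of Cartan-Hadamard manifolds can be embedded in Hilbert space. We prove that every $N$-point subset embeds with distortion at most $160\sqrt{\log N}$, whatever the dimension and the curvature of the manifold. This order is {\em optimal}: it is attained by subsets of homogeneous manifolds. The embedding is built from Riemannian logarithm maps, whose pole follows the centre of mass of an evolving probability measure. The same argument shows that, for any $N$-point metric space, the Euclidean distortion exceeds the quadratic average distortion by a factor of at most $O(\sqrt{\log N})$. In particular, $N$-point subsets of $L_p$, $p>2$, have distortion $O(p\sqrt{\log N})$.
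\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $(X,d)$ be a metric space with $N\geq 2$ points. Its {\em Euclidean distortion} $c_2(X)$ is the least number $c$ for which some map $\Phi:X\to\ell_2$ satisfies
\begin{equation}
\label{eqn:distortion}
d(x,y)\leq |\Phi(x)-\Phi(y)|\leq c\, d(x,y),\qquad\text{for all }x,y\in X.
\end{equation}
Motivated by John's theorem on normed spaces, Johnson and Lindenstrauss \cite{JL} asked whether $c_2(X)=O(\sqrt{\log N})$ for every $X$. Bourgain \cite{Bo85} showed that this is false, and proved the general bound $c_2(X)=O(\log N)$. Expander graphs show that his bound cannot be improved \cite{LLR}.

Much work has since gone into finding the geometries in which the Johnson-Lindenstrauss prediction does hold. It holds for planar graphs \cite{Rao} and for doubling spaces \cite{GKL}. For subsets of $L_1$ it was proved up to a factor $\log\log N$ in \cite{ALN}, and in full by Chang, Naor and Ren \cite{CNR}. For subsets of $L_p$ with $p>2$, Naor and Ren \cite{NR} obtained the bound $p^3(\log N)^{1/2+o(1)}$.

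Under non-positive curvature, the known results lie at two extremes. A simply connected complete manifold of pinched negative curvature embeds in a finite product of trees \cite{NPSS}. By \cite{Ma}, its $N$-point subsets then have distortion $O(\sqrt{\log\log N})$, with a constant that depends on the dimension and the pinching. Trees show that this order occurs \cite{Bo86}. On the other hand, singular CAT(0) spaces can contain expanders \cite{Gr01,Ko}, so for them Bourgain's bound is optimal. Cartan-Hadamard manifolds contain no expanders \cite{Gr03,IN}. However, this is a statement about the {\em average} distance in a set, while \eqref{eqn:distortion} concerns every pair of points, at every scale. We know of no upper bound better than $O(\log N)$ that is valid for all Cartan-Hadamard manifolds.

This paper is therefore concerned with the following question: {\em How large can the Euclidean distortion of $N$ points in a Cartan-Hadamard manifold be?} We show that the answer is of order $\sqrt{\log N}$. The upper bound has an absolute constant and needs no information on the dimension or the curvature. It applies, for instance, to positive definite matrices of any size with the affine-invariant metric. The matching lower bound holds already for homogeneous manifolds.

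Our starting point is an idea used by Fetecau and Park \cite[Sections 5 and 6]{FP} to find ground states of aggregation-diffusion energies. They move a probability measure to a tangent space by the Riemannian logarithm, which is $1$-Lipschitz by Rauch's theorem, and there compare its entropy with an interaction energy. The pole is a free parameter, which they tie to the measure by averaging or by placing it at the centre of mass. We use this freedom repeatedly. An unknown point $x\in X$ is observed through weak random measurements of $\log_o x$. After each one, we update a probability measure on $X$ and move the pole $o$ to its new centre of mass. The initial entropy $\log N$ then bounds the sum of all the quadratic interaction energies between $x$ and these measures. The resulting multiscale inequality (Theorem \ref{thm:entropy}) is our main tool.

Several other ingredients have precedents. The logarithm at a centre of mass is also what excludes expanders in \cite{Gr03,IN}. The measurement scheme is a discrete relative of Eldan's stochastic localization \cite{El} and of coding with feedback \cite{SK}. Square roots of likelihoods are used in a similar way in Bayesian statistics \cite{WH}, and partitions adapted to an evolving measure appear in \cite{ANNRW}. We combine scales according to volume growth, as in measured descent \cite{KLMN}. The lower bound uses the Fourier argument of Khot and Naor \cite{KN} for quotients of the cube, in a relative form reminiscent of \cite{AT}, together with the locally testable codes of \cite{DELLM,PK}.

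Section \ref{sect:prelim} fixes the setting and states the results. Section \ref{sect:geom} collects the differential geometry that we need. The lower bound is proved in Section \ref{sect:lower}. Section \ref{sect:entropy} establishes the entropy inequality, and Section \ref{sect:embed} derives from it the embedding and the random partitions. Section \ref{sect:general} treats general metric spaces. Two standard computations are placed in the Appendix.

\section{Assumptions and main results}
\label{sect:prelim}

\subsection{Assumptions, definitions and setup}
We work with the following two objects.
\smallskip

\noindent(\textbf{M}) $M$ is a Cartan-Hadamard manifold of any finite dimension, that is, a complete and simply connected Riemannian manifold with sectional curvatures at most $0$. We write $d$ for its distance and $\log_o:M\to T_oM$ for the inverse of the exponential map at $o$.
\smallskip

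\noindent(\textbf{X}) $(X,d)$ is a metric space with $N\geq2$ points. Subsets of $M$ carry the distance of $M$. We write $\calP(X)$ for the probability measures on $X$, $B(x,r)$ for the open ball in $X$, and $|B(x,r)|$ for its cardinality.
\smallskip

The symbol $\log$ without a subscript is the natural logarithm, and $|\cdot|$ applied to a real vector is the Hilbert norm.
\smallskip

{\em Property $(L_\alpha)$.} Let $\alpha\geq1$. We say that $X$ has property $(L_\alpha)$ if for every $\nu\in\calP(X)$ there is a $1$-Lipschitz map $F:X\to\ell_2$ such that
\begin{equation}
\label{eqn:L}
\sum_{y\in X}\nu(y)\,|F(x)-F(y)|^2\geq\frac1{\alpha^2}\sum_{y\in X}\nu(y)\,d(x,y)^2,\qquad\text{for all }x\in X.
\end{equation}
This is the only property of the Riemannian logarithm that the upper bounds use.
\smallskip

{\em Average distortion.} Following \cite{Rab,Na}, let $D(X)$ be the least $D\geq 1$ such that for every $\nu\in\calP(X)$ there is a $1$-Lipschitz map $f:X\to\ell_2$ with
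\begin{equation}
\label{eqn:avg}
\sum_{x,y\in X}\nu(x)\nu(y)\,|f(x)-f(y)|^2\geq\frac1{D^2}\sum_{x,y\in X}\nu(x)\nu(y)\,d(x,y)^2.
\end{equation}
Clearly $D(X)\leq c_2(X)$.

\subsection{Main results}
The first two theorems answer the question raised in the Introduction.

\begin{theorem}[Nonexistence of embeddings with small distortion]
\label{thm:lower}
There is a constant $c_0>0$ with the following property. For arbitrarily large $N$, there exist a homogeneous Cartan-Hadamard manifold $M$ and an $N$-point set $X\subset M$ such that
\[
c_2(X)\geq c_0\sqrt{\log N}.
\]
\end{theorem}

\begin{theorem}[Existence of an embedding: Cartan-Hadamard manifolds]
\label{thm:upper}
Every $N$-point subset $X$ of a Cartan-Hadamard manifold satisfies
\[
c_2(X)\leq160\sqrt{\log N}.
\]
\end{theorem}

The construction also yields random partitions into sets of small diameter.

\begin{theorem}[Existence of random partitions]
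\label{thm:partition}
Let $X$ be an $N$-point subset of a Cartan-Hadamard manifold, and let $\Delta>0$. There is a random partition of $X$ into sets of diameter at most $\Delta$ such that
\[
\mathbb P\big[x\text{ and }y\text{ lie in different sets}\big]\leq224\sqrt{\log N}\;\frac{d(x,y)}{\Delta},\qquad\text{for all }x,y\in X.
\]
\end{theorem}

Finally, the embedding theorem extends beyond manifolds.

\begin{theorem}[Existence of an embedding: general metric spaces]
\label{thm:general}
Every $N$-point metric space $X$ satisfies
\[
c_2(X)\leq640\,D(X)\sqrt{\log N}.
\]
\end{theorem}

\begin{corollary}
\label{cor:Lp}
There is an absolute constant $C$ such that $c_2(X)\leq Cp\sqrt{\log N}$ for every $2\leq p<\infty$ and every $N$-point set $X\subset L_p$.
\end{corollary}

\begin{remark}(Comparison with the linear case)
For subsets of Euclidean spaces, the order $\sqrt{\log N}$ in Theorem \ref{thm:partition} is known and optimal; see \cite{CCGGP,NR}. Thus negative curvature does not change the optimal order for partitions, although by Theorem \ref{thm:lower} it does obstruct embeddings. Corollary \ref{cor:Lp} removes the factor $(\log N)^{o(1)}$ from the bound of \cite{NR}, and replaces $p^3$ by $p$.
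\end{remark}

\begin{remark}(Scope of the lower bound)
The sets in Theorem \ref{thm:lower} have $D(X)\leq\sqrt2$, by Lemma \ref{lem:log} below. Hence the factor $\sqrt{\log N}$ in Theorem \ref{thm:general} is optimal too. Distortion is invariant under scaling, so the manifolds in Theorem \ref{thm:lower} may be taken to have curvatures in $[-1,0]$. Their dimensions grow with $N$. We do not determine the optimal order in a fixed dimension, nor for $L_p$.
\end{remark}

\section{Comparison results in differential geometry}
\label{sect:geom}

\subsection{The logarithm map at a centre of mass}
Let $M$ satisfy (\textbf{M}). Rauch's theorem \cite[Chapter 10]{doCarmo}, with $T_oM$ as the comparison space, gives
\begin{equation}
\label{eqn:Rauch}
|\log_ox-\log_oy|\leq d(x,y),\qquad |\log_ox|=d(o,x),\qquad\text{for all }o,x,y\in M.
\end{equation}
The next lemma is a quadratic version of the centre of mass estimates in \cite[Section 6]{FP}.

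\begin{lemma}
\label{lem:log}
Every finite set $X\subset M$ has property $(L_{\sqrt2})$.
\end{lemma}

\begin{proof}
Fix $\nu\in\calP(X)$. The function $o\mapsto\sum_y\nu(y)d(o,y)^2$ is smooth and tends to infinity at infinity, so it has a minimizer $o$. Its gradient vanishes there, which means that $\sum_y\nu(y)\log_oy=0$. The map $F=\log_o$ is $1$-Lipschitz by \eqref{eqn:Rauch}. Expanding the square, we get for every $x\in X$
\[
\sum_y\nu(y)|F(x)-F(y)|^2=\sum_y\nu(y)\big(d(o,x)^2+d(o,y)^2\big)\geq\frac12\sum_y\nu(y)\,d(x,y)^2 .\qedhere
\]
\end{proof}

\subsection{Curvature of exponentially warped products}
The manifolds for the lower bound belong to the following family of solvable Lie groups, a simple case of those studied in \cite{AW}.

\begin{lemma}
\label{lem:warped}
Let $Z$ be a finite set, and let $a_z\in\bbr^k$ and $b_z\in\bbr$ for $z\in Z$. Assume that $\ip{a_z}{a_{z'}}\geq0$ for all $z,z'\in Z$. Then $\bbr^k\times\bbr^Z$, with coordinates $(\xi,\eta)$ and metric
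\[
|\mathrm d\xi|^2+\sum_{z\in Z}e^{2(\ip{a_z}{\xi}+b_z)}\,\mathrm d\eta_z^2,
\]
is a homogeneous Cartan-Hadamard manifold.
\end{lemma}

\begin{proof}
This is a direct computation, given in Appendix \ref{app:warped}.
\end{proof}

\section{Nonexistence of embeddings with small distortion}
\label{sect:lower}

We will map the cube $\bbf_2^m$ into a manifold from Lemma \ref{lem:warped}. Its edges will have length $O(m^{-1/2})$ on average, while a certain translation will move every point by a distance of order one. Fourier analysis will show that this cannot be reproduced in Hilbert space.

For $v\in\bbf_2^m$, let $\mathrm{wt}(v)$ be its Hamming weight, and let $e_1,\dots,e_m$ be the standard basis. For a linear subspace $\calC\subset\bbf_2^m$, put $\|v\|=\min_{c\in\calC}\mathrm{wt}(v+c)$. We need the existence of good locally testable codes.

\begin{theorem}[{\cite[Theorem 1.1]{DELLM}}; see also \cite{PK}]
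\label{thm:LTC}
There are constants $r,\delta,\kappa\in(0,1)$ and $q\in\mathbb N$ with the following property. For arbitrarily large $m$, there exist a linear subspace $\calC\subset\bbf_2^m$ and a random set $S\subset\{1,\dots,m\}$ with at most $q$ elements, such that $\dim\calC\geq rm$, every non-zero element of $\calC$ has weight at least $\delta m$, and
\begin{equation}
\label{eqn:test}
\rho(v):=\mathbb P\big[\,v|_S\notin\calC|_S\,\big]\geq\kappa\,\frac{\|v\|}m,\qquad\text{for all }v\in\bbf_2^m.
\end{equation}
\end{theorem}

Here $\calC|_S$ is the space of restrictions of codewords to $S$. In the language of \cite{DELLM}, $S$ is the set of positions read by the tester. As the tester accepts all codewords, it can reject $v$ only if $v|_S\notin\calC|_S$.

Fix such a code with $m\geq12/\delta$, and set $\epsilon=\kappa\delta/8$. Choose $\beta\in(0,1/2)$ whose binary entropy $H(\beta)$ is less than $r$. At most $2^{(1-r)m}2^{H(\beta)m}<2^m$ vectors lie within Hamming distance $\beta m$ of the dual code $\calC^\perp$. Hence there is $\tau\in\bbf_2^m$ such that
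\begin{equation}
\label{eqn:tau}
\mathrm{wt}(\gamma)>\beta m,\qquad\text{for all }\gamma\in\tau+\calC^\perp .
\end{equation}
In particular $\tau\notin\calC^\perp$, so we can fix $c_*\in\calC$ with $\tau\cdot c_*=1$.

We now define two functions on $\bbf_2^m$. For the first, take a Euclidean space $\bbr^k$ with one orthonormal basis vector $\mathbf e_{T,\Gamma}$ for each possible value $T$ of $S$ and each coset $\Gamma\in\bbf_2^T/\calC|_T$. Put
\[
u(x)=\sum_T\sqrt{\mathbb P[S=T]}\;\mathbf e_{T,\;x|_T+\calC|_T}.
\]
Then $u(x)$ is a unit vector that depends only on $x+\calC$, and
\begin{equation}
\label{eqn:u}
\ip{u(x)}{u(z)}=1-\rho(x+z)\geq0,\qquad\text{for all }x,z\in\bbf_2^m.
\end{equation}

For the second, note that a vector $v$ with $\|v\|\leq\delta m/3$ has a unique nearest codeword $c(v)$. Put $s(v)=(-1)^{\tau\cdot c(v)}$ for such $v$, and $s(v)=0$ for all other $v$. Then
\begin{equation}
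\label{eqn:s}
s(0)=1,\qquad s(v+c)=(-1)^{\tau\cdot c}s(v),\qquad\text{for all }v\in\bbf_2^m,\ c\in\calC.
\end{equation}

Choose $\Lambda>0$ so large that $2^{1+m/2}e^{-\Lambda\epsilon}\leq m^{-1/2}$. Let $M=\bbr^k\times\bbr^{\bbf_2^m}$, with the metric
\[
|\mathrm d\xi|^2+\sum_{z\in\bbf_2^m}h_z(\xi)^2\,\mathrm d\eta_z^2,\qquad h_z(\xi)=\exp\big(\Lambda(\ip{u(z)}{\xi}-1+\epsilon)\big).
\]
By \eqref{eqn:u} and Lemma \ref{lem:warped}, $M$ is a homogeneous Cartan-Hadamard manifold. Define
\[
P:\bbf_2^m\to M,\qquad P(x)=\Big(u(x),\,\big(s(x+z)\big)_{z\in\bbf_2^m}\Big).
\]

\subsection{Behaviour at short distances}

\begin{proposition}
\label{prop:short}
For every $x\in\bbf_2^m$,
\[
\sum_{i=1}^md\big(P(x),P(x+e_i)\big)^2\leq4q+2.
\]
\end{proposition}

\begin{proof}
If $\|v\|\leq\delta m/4$, then $v+e_i$ is within distance $\delta m/4+1\leq\delta m/3$ of $c(v)$, so $s(v+e_i)=s(v)$. Therefore, by \eqref{eqn:test},
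\[
s(v+e_i)\neq s(v)\quad\Longrightarrow\quad\rho(v)\geq\kappa\delta/4=2\epsilon.
\]

Join $P(x)$ to $P(x+e_i)$ by two segments. On the first, keep $\xi=u(x)$ and move $\eta$ linearly to its final value. A coordinate $\eta_z$ changes by at most $2$, and it changes only if $\rho(x+z)\geq2\epsilon$. In that case $h_z(u(x))\leq e^{-\Lambda\epsilon}$ by \eqref{eqn:u}. So this segment has length at most $2^{1+m/2}e^{-\Lambda\epsilon}\leq m^{-1/2}$.

On the second segment, keep $\eta$ fixed and move $\xi$ to $u(x+e_i)$. Its length is $\sqrt{2\rho(e_i)}$. Thus
\[
d\big(P(x),P(x+e_i)\big)^2\leq4\rho(e_i)+2/m.
\]
Since $\rho(e_i)\leq\mathbb P[i\in S]$, we have $\sum_i\rho(e_i)\leq q$, and the claim follows.
\end{proof}

\subsection{Behaviour at long distances}

\begin{proposition}
\label{prop:long}
For every $x\in\bbf_2^m$, we have $d\big(P(x),P(x+c_*)\big)\geq2\epsilon$.
\end{proposition}

\begin{proof}
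Both points have $\xi=u(x)$. By \eqref{eqn:s}, their coordinates $\eta_x$ are $1$ and $-1$. Take any curve joining them. If it stays in the region $\ip{u(x)}{\xi}\geq1-\epsilon$, then $h_x\geq1$ along it, and its length is at least $2$. Otherwise its projection on $\bbr^k$ travels a distance at least $\epsilon$ from $u(x)$ and comes back, so its length is at least $2\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $X\subset M$ be any set of $N=2^m$ points that contains the image of $P$. Let $\Phi$ satisfy \eqref{eqn:distortion} with constant $c_2(X)$, and expand
\[
f(x):=\Phi(P(x))=\sum_{\gamma\in\bbf_2^m}(-1)^{\gamma\cdot x}\hat f(\gamma).
\]
By \eqref{eqn:s}, $f$ is invariant under translations by $\calC\cap\tau^\perp$. Hence $\hat f$ is supported on $\calC^\perp\cup(\tau+\calC^\perp)$. We have $\gamma\cdot c_*=0$ on the first of these two sets and $\gamma\cdot c_*=1$ on the second. Average over $x\in\bbf_2^m$, and use Parseval's identity and \eqref{eqn:tau}, to obtain
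\begin{align*}
\sum_{i=1}^m\mathbb E\,|f(x)-f(x+e_i)|^2&=4\sum_\gamma\mathrm{wt}(\gamma)|\hat f(\gamma)|^2\\
&\geq4\beta m\sum_{\gamma\in\tau+\calC^\perp}|\hat f(\gamma)|^2=\beta m\,\mathbb E\,|f(x)-f(x+c_*)|^2 .
\end{align*}
Propositions \ref{prop:short} and \ref{prop:long} now give $(4q+2)\,c_2(X)^2\geq4\epsilon^2\beta m$. The constants $q,\epsilon,\beta$ do not depend on $m$, and $m\geq\log N$.
\end{proof}

\section{A multiscale entropy inequality}
\label{sect:entropy}

By a {\em kernel} on $X$ we mean a function $K:X\times X\to[0,1]$ with $K(x,\cdot)\in\calP(X)$ for all $x$. The next theorem provides one kernel for each length $2^{-j}$. It varies slowly on that length, and the errors of all the kernels together are controlled by $\log N$. By Lemma \ref{lem:log}, the theorem applies with $\alpha=\sqrt2$ to subsets of Cartan-Hadamard manifolds.

\begin{theorem}[Multiscale entropy inequality]
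\label{thm:entropy}
Let $X$ have $N$ points, diameter $1$, and property $(L_\alpha)$. Then there are kernels $K_0,K_1,\dots$ on $X$ such that, for all $x,y\in X$,
\begin{equation}
\label{eqn:K-lip}
\sum_{z\in X}\Big(\sqrt{K_j(x,z)}-\sqrt{K_j(y,z)}\Big)^2\leq4^{j+1}d(x,y)^2,\qquad\text{for all }j\geq0,
\end{equation}
and
\begin{equation}
\label{eqn:K-sum}
\sum_{j\geq0}4^j\sum_{z\in X}K_j(x,z)\,d(x,z)^2\leq\alpha^2\log N.
\end{equation}
\end{theorem}

\begin{proof}
Set $L=4N$ and $\Sigma=\{1,\dots,N\}\times\{-1,1\}$.
\smallskip

{\em \underline{Step 1.} (One measurement)}
Given $\nu\in\calP(X)$, choose $F$ as in \eqref{eqn:L}. After an isometry of the target, we may assume that $F$ takes values in the closed unit ball of $\bbr^N$. For $\sigma=(l,\pm1)\in\Sigma$, put
\[
a_\nu(x,\sigma)=\frac1{\sqrt N}\cos\Big(\frac\pi4\pm\frac{F_l(x)}2\Big).
\]
These numbers are positive, because $1/2<\pi/4$. Regard $a_\nu(x)$ as a vector in $\bbr^\Sigma$. Then
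\[
\ip{a_\nu(x)}{a_\nu(y)}=\frac1N\sum_{l=1}^N\cos\frac{F_l(x)-F_l(y)}2 ,
\]
and in particular $|a_\nu(x)|=1$. We have $t^2/3\leq1-\cos t\leq t^2/2$ for $|t|\leq1$. Since $F$ is $1$-Lipschitz and satisfies \eqref{eqn:L}, it follows that
\begin{align}
\ip{a_\nu(x)}{a_\nu(y)}&\geq1-\frac{d(x,y)^2}{2L},\label{eqn:one-a}\\
\sum_y\nu(y)\ip{a_\nu(x)}{a_\nu(y)}&\leq1-\frac1{3L\alpha^2}\sum_y\nu(y)\,d(x,y)^2.\label{eqn:one-b}
\end{align}

{\em \underline{Step 2.} (Moving the pole)}
To each finite word $\omega$ in the alphabet $\Sigma$ we attach a positive function $A_\omega$ on $X$ and a measure $\nu_\omega\in\calP(X)$. For the empty word, $A_\emptyset=1$. Recursively, let
\[
\nu_\omega(x)=\frac{A_\omega(x)}{\sum_yA_\omega(y)},\qquad A_{\omega\sigma}(x)=A_\omega(x)\,a_{\nu_\omega}(x,\sigma).
\]
On a manifold, the measurement that follows $\omega$ thus uses the logarithm at the centre of mass of $\nu_\omega$. Induction on $k$, with $|a_\nu(x)|=1$ and \eqref{eqn:one-a}, gives
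\begin{equation}
\label{eqn:affinity}
\sum_{\omega\in\Sigma^k}A_\omega(x)^2=1,\qquad\sum_{\omega\in\Sigma^k}A_\omega(x)A_\omega(y)\geq\Big(1-\frac{d(x,y)^2}{2L}\Big)^k\geq1-\frac{k\,d(x,y)^2}{2L}.
\end{equation}
Therefore
\[
Q_k(x,z)=\sum_{\omega\in\Sigma^k}A_\omega(x)^2\,\nu_\omega(z)
\]
defines a kernel on $X$.
\smallskip

{\em \underline{Step 3.} (Decay of the entropy)}
Fix $x\in X$, and consider
\[
H_k=-\sum_{\omega\in\Sigma^k}A_\omega(x)^2\log\nu_\omega(x).
\]
Then $H_0=\log N$ and $H_k\geq0$. Fix a word $\omega$ and write $a=a_{\nu_\omega}$. By definition,
\[
\frac{\nu_\omega(x)}{\nu_{\omega\sigma}(x)}=\sum_y\nu_\omega(y)\,\frac{a(y,\sigma)}{a(x,\sigma)}.
\]
Using $\log t\leq t-1$ and then \eqref{eqn:one-b}, we find
\begin{align*}
\sum_{\sigma\in\Sigma}a(x,\sigma)^2\log\frac{\nu_\omega(x)}{\nu_{\omega\sigma}(x)}&\leq\sum_y\nu_\omega(y)\ip{a(x)}{a(y)}-1\\
&\leq-\frac1{3L\alpha^2}\sum_y\nu_\omega(y)\,d(x,y)^2 .
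\end{align*}
Multiply by $A_\omega(x)^2$ and sum over $\omega\in\Sigma^k$. The left-hand side becomes $H_{k+1}-H_k$. Summing over $k$, we conclude that
\begin{equation}
\label{eqn:Q-sum}
\sum_{k\geq0}\sum_zQ_k(x,z)\,d(x,z)^2\leq3L\alpha^2\log N.
\end{equation}

{\em \underline{Step 4.} (Grouping by scale)}
Let $K_j$ be the average of the $3L4^j$ kernels $Q_k$ with $L4^j\leq k<L4^{j+1}$. Then \eqref{eqn:K-sum} follows from \eqref{eqn:Q-sum}. For each $z$, the Cauchy-Schwarz inequality gives
\[
\sqrt{K_j(x,z)K_j(y,z)}\geq\frac1{3L4^j}\sum_{k=L4^j}^{L4^{j+1}-1}\ \sum_{\omega\in\Sigma^k}A_\omega(x)A_\omega(y)\,\nu_\omega(z).
\]
Sum over $z$ and use \eqref{eqn:affinity} to get
\[
\sum_z\sqrt{K_j(x,z)K_j(y,z)}\geq1-\tfrac12\,4^{j+1}d(x,y)^2 .
\]
This is equivalent to \eqref{eqn:K-lip}.
\end{proof}

\begin{remark}
It is important that \eqref{eqn:K-sum} holds for {\em every} $x$, and not only on average. Also, entropy is measured here against the counting measure on $X$. For this reason the Jacobian of the exponential map, which requires a lower curvature bound in \cite{FP}, never appears.
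\end{remark}

\section{Existence of an embedding: Cartan-Hadamard manifolds}
\label{sect:embed}

In this section $X$ has $N$ points, diameter $1$, and property $(L_\alpha)$. The condition on the diameter costs nothing, since all our statements are invariant under scaling.

We first construct one map for each length $2^{-i}$. The idea is to sample a point from $K_i(x,\cdot)$, then from $K_{i+1}(x,\cdot)$, and so on, until a sample lands near $x$.

\begin{proposition}[Maps at a single scale]
\label{prop:scale}
There are maps $\Psi_i:X\to\ell_2(\mathbb N_0\times X)$ and functions $T_i:X\to[0,\infty)$, $i\geq0$, such that for all $x,y\in X$:
\begin{enumerate}
\item[(i)] $|\Psi_i(x)|=1$, and the coordinate $(j,z)$ of $\Psi_i(x)$ vanishes if $d(x,z)\geq2\cdot2^{-i}$;
\item[(ii)] $|\Psi_i(x)-\Psi_i(y)|^2\leq16\cdot4^i\big(1+2T_i(x)+2T_i(y)\big)\,d(x,y)^2$;
\item[(iii)] $\sum_{i\geq0}T_i(x)\leq\frac43\alpha^2\log N$.
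\end{enumerate}
\end{proposition}

\begin{proof}
Take the kernels of Theorem \ref{thm:entropy}, and set
\[
t_{ij}(x)=\sum_{z:\ d(x,z)>2^{-i}}K_j(x,z),\qquad T_i(x)=4^{-i}\sum_{j\geq i}4^jt_{ij}(x).
\]
For $t>0$ we have $\sum_{i:\,2^{-i}<t}4^{-i}\leq\frac43t^2$. Exchanging the sums, we see that (iii) follows from \eqref{eqn:K-sum}. In particular, $t_{ij}(x)\to0$ as $j\to\infty$.

Now fix $i$, and let
\[
\theta(x,z)=\frac\pi2\min\big\{1,\,(2^id(x,z)-1)_+\big\}.
\]
For $j\geq i$, define $\psi_j(x)\in\bbr^X$ and $r_j(x)\in[0,1]$ by
\[
\psi_j(x)(z)=\sqrt{K_j(x,z)}\cos\theta(x,z),\qquad r_j(x)^2=\sum_zK_j(x,z)\sin^2\theta(x,z).
\]
Then $v_j(x)=(\psi_j(x),r_j(x))$ is a unit vector, and $r_j(x)^2\leq t_{ij}(x)$.

Consider the map that sends $x$ to the vector with components
\[
\sqrt{K_j(x,z)}\,\big(\cos\theta(x,z),\sin\theta(x,z)\big),\qquad z\in X.
\]
By \eqref{eqn:K-lip}, its Lipschitz constant is at most $2^{j+1}+\frac\pi22^i\leq2^{j+2}$. Replacing the sine components by their joint norm does not increase distances, so
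\begin{equation}
\label{eqn:v}
|v_j(x)-v_j(y)|^2\leq16\cdot4^j\,d(x,y)^2.
\end{equation}

Let $R_i(x)=1$ and $R_{j+1}(x)=R_j(x)r_j(x)$, and note that $R_j(x)\to0$. The coordinate $(j,z)$ of $\Psi_i(x)$ is defined to be $R_j(x)\psi_j(x)(z)$ for $j\geq i$, and $0$ for $j<i$. We have
\[
\ip{\psi_j(x)}{\psi_j(y)}=1-r_j(x)r_j(y)-\tfrac12|v_j(x)-v_j(y)|^2 .
\]
Multiply by $R_j(x)R_j(y)$ and sum over $j\geq i$. The first two terms telescope, and we obtain
\begin{equation}
\label{eqn:telescope}
\ip{\Psi_i(x)}{\Psi_i(y)}=1-\frac12\sum_{j\geq i}R_j(x)R_j(y)\,|v_j(x)-v_j(y)|^2 .
\end{equation}
The case $y=x$ gives $|\Psi_i(x)|=1$. The rest of (i) follows from the definition of $\theta$. Finally,
\[
R_{j+1}(x)R_{j+1}(y)\leq r_j(x)r_j(y)\leq\tfrac12\big(t_{ij}(x)+t_{ij}(y)\big).
\]
Together with \eqref{eqn:v} and \eqref{eqn:telescope}, this yields
\[
|\Psi_i(x)-\Psi_i(y)|^2\leq16\,d(x,y)^2\Big(4^i+2\sum_{j\geq i}4^j\big(t_{ij}(x)+t_{ij}(y)\big)\Big),
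\]
which is (ii).
\end{proof}

The term $1$ in (ii) cannot be summed over all scales. The following weights switch it off at all but $O(\log N)$ of them.

\begin{lemma}
\label{lem:weights}
There are $1$-Lipschitz functions $w_i:X\to[0,2^{-i}]$, $i\geq0$, such that:
\begin{enumerate}
\item[(i)] for each $x$, at most $6\log N$ of the numbers $w_i(x)$ are non-zero;
\item[(ii)] if $4\cdot2^{-i}\leq d(x,y)<8\cdot2^{-i}$, then $\max\{w_i(x),w_i(y)\}=2^{-i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=2^{-i}$, and set
\[
G_i=\big\{x\in X:\ |B(x,10\Delta)|\geq2|B(x,2\Delta)|\big\},\qquad w_i(x)=\big(\Delta-d(x,G_i)\big)_+ ,
\]
with $w_i=0$ if $G_i$ is empty. In the situation of (ii), the balls $B(x,2\Delta)$ and $B(y,2\Delta)$ are disjoint, and both lie in $B(x,10\Delta)\cap B(y,10\Delta)$. The centre of the one with fewer points then belongs to $G_i$, which proves (ii).

If $w_i(x)>0$, there is $x'\in G_i$ with $d(x,x')<\Delta$. Hence
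\[
|B(x,16\Delta)|\geq|B(x',10\Delta)|\geq2|B(x',2\Delta)|\geq2|B(x,\Delta)|.
\]
This can happen for at most $\log N/\log2$ values of $i$ in each residue class modulo $4$. Since $4/\log2<6$, we get (i).
\end{proof}

\begin{proposition}
\label{prop:embed}
Every $N$-point metric space with property $(L_\alpha)$ satisfies $c_2(X)\leq112\,\alpha\sqrt{\log N}$.
\end{proposition}

\begin{proof}
Define $\Phi(x)=\big(w_i(x)\Psi_i(x)\big)_{i\geq0}$, with values in the orthogonal sum of copies of $\ell_2(\mathbb N_0\times X)$.
\smallskip

{\em \underline{Part 1.} (Upper bound)}
Since $\Psi_i$ takes values in the unit sphere,
\[
|\Phi(x)-\Phi(y)|^2=\sum_i\big(w_i(x)-w_i(y)\big)^2+\sum_iw_i(x)w_i(y)\,|\Psi_i(x)-\Psi_i(y)|^2 .
\]
By Lemma \ref{lem:weights}, the first sum has at most $12\log N$ non-zero terms, each at most $d(x,y)^2$. The second sum has at most $6\log N$ non-zero terms, and $w_i(x)w_i(y)\leq4^{-i}$. Proposition \ref{prop:scale} therefore gives
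\[
\frac{|\Phi(x)-\Phi(y)|^2}{d(x,y)^2}\leq12\log N+16\Big(6+\frac{16}3\alpha^2\Big)\log N\leq196\,\alpha^2\log N.
\]

{\em \underline{Part 2.} (Lower bound)}
Let $x\neq y$. As $d(x,y)\leq1$, there is $i\geq2$ with $4\cdot2^{-i}\leq d(x,y)<8\cdot2^{-i}$. By Proposition \ref{prop:scale}(i), the vectors $\Psi_i(x)$ and $\Psi_i(y)$ have disjoint supports. By Lemma \ref{lem:weights}(ii),
\[
|\Phi(x)-\Phi(y)|^2\geq w_i(x)^2+w_i(y)^2\geq4^{-i}\geq\frac{d(x,y)^2}{64}.
\]
Thus $8\Phi$ satisfies \eqref{eqn:distortion} with $c=8\cdot14\,\alpha\sqrt{\log N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Combine Lemma \ref{lem:log} with Proposition \ref{prop:embed}, and note that $112\sqrt2<160$.
\end{proof}

To pass to partitions we use correlated sampling, as in \cite{KT}.

\begin{lemma}
\label{lem:sampling}
Let $(\pi_x)_{x\in X}$ be probability measures on a countable set. There are jointly distributed random variables $Y_x$, with laws $\pi_x$, such that $\mathbb P[Y_x\neq Y_y]\leq\|\pi_x-\pi_y\|_1$ for all $x,y\in X$.
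\end{lemma}

\begin{proof}
The short argument is recalled in Appendix \ref{app:sampling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partition}]
We may assume that $\Delta<1$, the diameter of $X$. Choose $i$ with $\Delta/8<2^{-i}\leq\Delta/4$, and use Proposition \ref{prop:scale} with $\alpha=\sqrt2$. Let $\pi_x$ be the probability measure on $\mathbb N_0\times X$ whose weights are the squared coordinates of $\Psi_i(x)$. Partition $X$ according to the value of the variable $Y_x$ from Lemma \ref{lem:sampling}.

The points with $Y_x=(j,z)$ lie in $B(z,2\cdot2^{-i})$, so each part has diameter at most $\Delta$. By the Cauchy-Schwarz inequality and Proposition \ref{prop:scale},
\[
\|\pi_x-\pi_y\|_1\leq2|\Psi_i(x)-\Psi_i(y)|\leq\frac{64}\Delta\Big(1+\frac{32}3\log N\Big)^{1/2}d(x,y).
\]
For $N\geq2$, the square root is at most $\frac72\sqrt{\log N}$.
\end{proof}

\section{Existence of an embedding for general metric spaces}
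\label{sect:general}

It remains to find a substitute for the Riemannian logarithm. An embedding that is good on average, together with the distance to a central point, is enough.

\begin{lemma}
\label{lem:avg}
Every finite metric space $X$ has property $(L_\alpha)$ with $\alpha=\sqrt{32}\,D(X)$.
\end{lemma}

\begin{proof}
Write $D=D(X)$, fix $\nu\in\calP(X)$, and take $f$ as in \eqref{eqn:avg}. Set $V=\sum_{x,y}\nu(x)\nu(y)d(x,y)^2$, and choose $o\in X$ with $\sum_y\nu(y)d(o,y)^2\leq V$. The map
\[
F=\tfrac1{\sqrt2}\big(f,\ d(o,\cdot)\big)
\]
is $1$-Lipschitz. For $x\in X$, put
\[
I_1=\sum_y\nu(y)|f(x)-f(y)|^2,\qquad I_2=\sum_y\nu(y)\big(d(o,x)-d(o,y)\big)^2.
\]
The sum $I_1$ is at least the variance of $f$ under $\nu$, so $I_1\geq V/(2D^2)$. Moreover, $d(x,y)\leq|d(o,x)-d(o,y)|+2d(o,y)$. Hence
\[
\sum_y\nu(y)d(x,y)^2\leq2I_2+8V\leq16D^2(I_1+I_2)=32D^2\sum_y\nu(y)|F(x)-F(y)|^2.\qedhere
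\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Combine Lemma \ref{lem:avg} with Proposition \ref{prop:embed}, and note that $112\sqrt{32}<640$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
Naor \cite{Na} proved that there is an absolute constant $C'$ with the following property. For $2\leq p<\infty$ and any $x_1,\dots,x_k\in L_p$, there are $y_1,\dots,y_k\in\ell_2$ such that
\[
|y_i-y_j|\leq C'p\,\|x_i-x_j\|_p\quad\text{for all }i,j,\qquad\sum_{i,j}|y_i-y_j|^2=\sum_{i,j}\|x_i-x_j\|_p^2 .
\]
Listing the points of $X$ with repetitions, we obtain \eqref{eqn:avg} with $D=C'p$ for every $\nu$ with positive rational weights. The $1$-Lipschitz maps $X\to\bbr^N$ that vanish at a given point form a compact set, so \eqref{eqn:avg} extends to all $\nu\in\calP(X)$. Thus $D(X)\leq C'p$, and Theorem \ref{thm:general} applies.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:warped}}
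\label{app:warped}

The maps
\[
(\xi,\eta)\mapsto\Big(\xi+\xi^0,\ \big(e^{-\ip{a_z}{\xi^0}}\eta_z+\eta^0_z\big)_{z\in Z}\Big)
\]
are isometries and act transitively. The manifold is therefore homogeneous, and hence complete. It is clearly simply connected.

Use the orthonormal coframe $\omega^l=\mathrm d\xi_l$, $1\leq l\leq k$, and $\omega^z=e^{\ip{a_z}{\xi}+b_z}\mathrm d\eta_z$, $z\in Z$. Identify $a_z$ with the $1$-form $\sum_la_{z,l}\omega^l$. Then $\mathrm d\omega^l=0$ and $\mathrm d\omega^z=a_z\wedge\omega^z$. So the only non-zero connection forms are $\omega^z_l=-\omega^l_z=a_{z,l}\,\omega^z$, and the curvature forms are
\[
\Omega^l_{l'}=0,\qquad\Omega^z_l=a_{z,l}\;a_z\wedge\omega^z,\qquad\Omega^z_{z'}=-\ip{a_z}{a_{z'}}\,\omega^z\wedge\omega^{z'}.
\]
Consequently, the sectional curvature of the plane spanned by orthonormal vectors $U,W$ equals
\[
-\sum_z\big((a_z\wedge\omega^z)(U,W)\big)^2-\frac12\sum_{z\neq z'}\ip{a_z}{a_{z'}}\big((\omega^z\wedge\omega^{z'})(U,W)\big)^2 .
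\]
This is non-positive under the assumption of the lemma. \qed

\section{Proof of Lemma \ref{lem:sampling}}
\label{app:sampling}

Let $E$ be the countable set. Take a Poisson process on $E\times[0,1]\times[0,\infty)$, whose intensity is the product of counting measure and Lebesgue measure. Among its points $(e,s,t)$ with $s<\pi_x(e)$, select the one with the smallest $t$, and let $Y_x$ be its first coordinate. Then $Y_x$ has law $\pi_x$.

Given $x$ and $y$, consider the first point with $s<\max\{\pi_x(e),\pi_y(e)\}$. If it also satisfies $s<\min\{\pi_x(e),\pi_y(e)\}$, then $Y_x=Y_y$. Hence
\[
\mathbb P[Y_x\neq Y_y]\leq\frac{\sum_e|\pi_x(e)-\pi_y(e)|}{\sum_e\max\{\pi_x(e),\pi_y(e)\}}\leq\|\pi_x-\pi_y\|_1 .
\]
\qed

\begin{thebibliography}{99}

\bibitem{ANNRW} A.~Andoni, A.~Naor, A.~Nikolov, I.~Razenshteyn, and E.~Waingarten. Data-dependent hashing via nonlinear spectral gaps. In {\em Proc. 50th STOC}, 2018.

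\bibitem{ALN} S.~Arora, J.~R. Lee, and A.~Naor. Euclidean distortion and the sparsest cut. {\em J. Amer. Math. Soc.}, 21, 2008.

\bibitem{AT} G.~Arzhantseva and R.~Tessera. Relative expanders. {\em Geom. Funct. Anal.}, 25, 2015.

\bibitem{AW} R.~Azencott and E.~N. Wilson. Homogeneous manifolds with negative curvature. I. {\em Trans. Amer. Math. Soc.}, 215, 1976.

\bibitem{Bo85} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. {\em Israel J. Math.}, 52, 1985.

\bibitem{Bo86} J.~Bourgain. The metrical interpretation of superreflexivity in Banach spaces. {\em Israel J. Math.}, 56, 1986.

\bibitem{CNR} A.~Chang, A.~Naor, and K.~Ren. Random zero sets with local growth guarantees. Preprint, 2024.

\bibitem{CCGGP} M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin. Approximating a finite metric by a small number of tree metrics. In {\em Proc. 39th FOCS}, 1998.

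\bibitem{DELLM} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes. Locally testable codes with constant rate, distance, and locality. In {\em Proc. 54th STOC}, 2022.

\bibitem{doCarmo} M.~P. do~Carmo. {\em Riemannian Geometry}. Birkh\"auser, 1992.

\bibitem{El} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. {\em Geom. Funct. Anal.}, 23, 2013.

\bibitem{FP} R.~C. Fetecau and H.~Park. Ground states for aggregation-diffusion models on Cartan-Hadamard manifolds. arXiv:2306.04856, 2023.

\bibitem{Gr01} M.~Gromov. CAT($\kappa$)-spaces: construction and concentration. {\em Zap. Nauchn. Sem. POMI}, 280, 2001.

\bibitem{Gr03} M.~Gromov. Random walk in random groups. {\em Geom. Funct. Anal.}, 13, 2003.

\bibitem{GKL} A.~Gupta, R.~Krauthgamer, and J.~R. Lee. Bounded geometries, fractals, and low-distortion embeddings. In {\em Proc. 44th FOCS}, 2003.

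\bibitem{IN} H.~Izeki and S.~Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. {\em Geom. Dedicata}, 114, 2005.

\bibitem{JL} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26, 1984.

\bibitem{KN} S.~Khot and A.~Naor. Nonembeddability theorems via Fourier analysis. {\em Math. Ann.}, 334, 2006.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. {\em J. ACM}, 49, 2002.

\bibitem{Ko} T.~Kondo. CAT(0) spaces and expanders. {\em Math. Z.}, 271, 2012.

\bibitem{KLMN} R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor. Measured descent: a new embedding method for finite metrics. {\em Geom. Funct. Anal.}, 15, 2005.

\bibitem{LLR} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica}, 15, 1995.

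\bibitem{Ma} J.~Matou\v{s}ek. On embedding trees into uniformly convex Banach spaces. {\em Israel J. Math.}, 114, 1999.

\bibitem{Na} A.~Naor. Comparison of metric spectral gaps. {\em Anal. Geom. Metr. Spaces}, 2, 2014.

\bibitem{NPSS} A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield. Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces. {\em Duke Math. J.}, 134, 2006.

\bibitem{NR} A.~Naor and K.~Ren. Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$. Preprint, 2025.

\bibitem{PK} P.~Panteleev and G.~Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. In {\em Proc. 54th STOC}, 2022.

\bibitem{Rab} Y.~Rabinovich. On average distortion of embedding metrics into the line. {\em Discrete Comput. Geom.}, 39, 2008.

\bibitem{Rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In {\em Proc. 15th Symposium on Computational Geometry}, 1999.

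\bibitem{SK} J.~P.~M. Schalkwijk and T.~Kailath. A coding scheme for additive noise channels with feedback. I. {\em IEEE Trans. Inform. Theory}, 12, 1966.

\bibitem{WH} S.~Walker and N.~L. Hjort. On Bayesian consistency. {\em J. R. Stat. Soc. Ser. B}, 63, 2001.

\end{thebibliography}

\end{document}
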